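\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\allowdisplaybreaks

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\eff}{\mathrm{eff}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\title[Singularities of primitive symplectic orbifolds]{Delocalized Todd classes
and boundedness of singularities of primitive symplectic orbifolds}
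\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the singularities of primitive symplectic orbifolds are bounded in
every dimension: the orders of the local groups and the number of irreducible
components of the singular locus admit bounds depending only on the dimension.
The Chern numbers of all twisted sectors also take only finitely many values. No
assumption is made on projectivity, on the second Betti number or on Lagrangian
fibrations. The proof combines the positivity of each term in Kawasaki's formula
for $\chi(\cO_X)$ with a Hitchin--Sawon formula for twisted sectors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we show that only finitely many quotient singularities occur on
primitive symplectic orbifolds of a given dimension, and we bound the number of
components of their singular loci. This extends to all dimensions, and to
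non-isolated singularities, finiteness results of Fu and Menet \cite{FM} for
fourfolds.

\subsection{Symplectic orbifolds and their sectors}
All orbifolds are compact and complex. An orbifold $X$ is covered by charts
$[U/G]$, where $U$ is a ball in a complex vector space and $G$ is a finite group
acting linearly. The stabilizer $G_x$ of a point is its \emph{local group}.

\begin{df}
A \emph{symplectic orbifold} is a connected effective K\"ahler orbifold $X$, of
dimension $2n$, with an everywhere non-degenerate holomorphic $2$-form $\sigma$.
It is \emph{primitive} if $h^{2,0}(X)=1$.
\end{df}

This notion goes back to Fujiki \cite{Fu}. It is often required that the singular
locus have codimension at least four, but we allow codimension two. In
particular, the definition covers the irreducible symplectic varieties with
quotient singularities.

The \emph{inertia orbifold} $IX$ has the charts $[\bigsqcup_{g\in G}U^g/G]$. Its
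connected components are the \emph{sectors} of $X$. One of them is $X$ itself.
The others are called \emph{twisted}, and the union of their images is the
singular locus of $X$. On a sector $F$, the tautological automorphism $g$
decomposes the tangent bundle of $X$ into eigenbundles:
\begin{equation}\label{eigen}
E:=T_X|_F=\bigoplus_\zeta E_\zeta,\qquad E_1=T_F,\qquad
N:=\bigoplus_{\zeta\neq1}E_\zeta .
\end{equation}
The form $\sigma$ is non-degenerate on $F$, and we write $\dim F=2k$. Integrals
are taken in the orbifold sense, so that the integral over a chart is divided by
the order of its group.

\begin{df}
The \emph{Chern numbers of a sector} $F$ are the integrals over $F$ of the
monomials of total degree $2k$ in the classes $c_j(E_\zeta)$.
\end{df}

\subsection{Boundedness statements}
Primitive symplectic varieties of a fixed dimension are expected to form finitely
many deformation families. For orbifolds this predicts that the singularities are
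bounded. In dimension two the prediction is classical. In dimension four, and for
isolated singularities, Fu and Menet \cite{FM} proved that there are at most $91$
singular points and bounded their local groups, using relations among Betti
numbers which are particular to that dimension. In arbitrary dimension, Engel,
Filipazzi, Greer, Mauri and Svaldi \cite{EFGMS} proved finiteness of deformation
classes for primitive symplectic varieties with a Lagrangian fibration. In
combination with the SYZ conjecture for singular varieties, their theorem applies
when $b_2\geq5$. Our main result needs none of these hypotheses.

\begin{thm}\label{main}
For every $n$ there are integers $M(n)$ and $s(n)$, and a finite set
$\mathcal C(n)$ of rational numbers, such that every primitive symplectic
orbifold $X$ of dimension $2n$ has the following properties.
\begin{enumerate}
\item[(a)] All local groups of $X$ have order at most $M(n)$.
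\item[(b)] $X$ has at most $s(n)$ sectors. In particular, its singular locus has
at most $s(n)$ irreducible components.
\item[(c)] All Chern numbers of all sectors of $X$ belong to $\mathcal C(n)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor1}
Let $X$ range over the primitive symplectic orbifolds of dimension $2n$.
\begin{enumerate}
\item[(a)] Only finitely many analytic germs $(X,x)$ occur, and $M(n)!\cdot D$ is
Cartier for every Weil divisor $D$ on $X$.
\item[(b)] The $\chi_y$-genus, the signature, the topological Euler
characteristic and the stringy Euler characteristic of $X$ take only finitely
many values.
\item[(c)] If $X$ is not a finite quotient of a complex torus, then the degree of
a connected finite covering of $X_{\rm reg}$ is bounded in terms of $n$.
\end{enumerate}
\end{cor}

The constants in Theorem \ref{main} come from an induction on $n$, and we do not
estimate them. For isolated singular points there are explicit bounds. Let $j_n$
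be a Jordan constant, so that every finite subgroup of $GL_{2n}(\bC)$ has an
abelian subgroup of index at most $j_n$.

\begin{cor}\label{cor2}
A symplectic orbifold $X$ of dimension $2n$ has at most $2^{2n+1}\chi(\cO_X)$
isolated singular points. The local group at each of them has order at most
$j_n^2(4\pi)^{2n}\chi(\cO_X)$.
\end{cor}

Here $\chi(\cO_X)\leq4^n$, and $\chi(\cO_X)=n+1$ if $X$ is an irreducible
symplectic variety. The first bound is attained by the quotient of a complex
torus by $\pm1$.

\subsection{Delocalized Todd classes}
Kawasaki's Riemann--Roch theorem \cite{Kaw} writes $\chi(\cO_X)$ as a sum of
terms $t(F)$ indexed by the sectors:
\begin{equation}\label{kawasaki}
\chi(\cO_X)=\sum_F t(F),\qquad t(F):=\int_F\td_F,\qquad
\td_F=\frac{v_F^2}{\det(1-g|_N)} .
\end{equation}
The class $\td_F$ is the component on $F$ of the delocalized Todd class of $X$,
and $v_F=1+\cdots$ is its normalized square root; see Section \ref{sec2}. We
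deduce Theorem \ref{main} from two properties of these classes. The first says
that there is no cancellation in \eqref{kawasaki}.

\begin{thm}\label{pos}
For every sector $F$ of a symplectic orbifold, $t(F)$ is real and non-negative.
Every Chern number of $F$ has absolute value at most $C\cdot t(F)$, where $C$
depends only on the eigenvalues of $g$ on $E$ and their multiplicities.
\end{thm}

This gives no information about a sector whose Chern numbers all vanish, such as
a torus with flat normal bundle. The second property excludes such sectors.

\begin{thm}\label{hs}
Let $X$ be a primitive symplectic orbifold of dimension $2n$, and put
\begin{equation}\label{lambda}
\lambda:=\frac{n\int_Xc_2(X)\,(\sigma\bar\sigma)^{n-1}}
{24\int_X(\sigma\bar\sigma)^n}.
\end{equation}
Then $\lambda>0$ unless $X$ is a finite quotient of a complex torus, and every
sector $F$, of dimension $2k$, satisfies
\begin{equation}\label{hsformula}
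\int_Fv_F=\frac{\lambda^k}{(k!)^2}\int_F(\sigma\bar\sigma)^k .
\end{equation}
\end{thm}

The right-hand side of \eqref{hsformula} does not involve the eigenvalues of
$g$. We use this independence, in degree two, to compare different elements with
the same fixed locus. The comparison shows that a very large local group produces
a fixed locus with flat normal bundle. This locus is a hyperk\"ahler orbifold of
smaller dimension, and induction shows that the sectors above it would contribute
too much to \eqref{kawasaki}.

\medskip

We end by indicating the origin of the tools. For a manifold and $F=X$, formula
\eqref{hsformula} is due to Hitchin and Sawon \cite{HS}, who used
Rozansky--Witten theory \cite{RW,Kap} and the wheeling theorem \cite{BLT}. The
differential equation behind it appears in work of Nieper-Wi{\ss}kirchen
\cite{NW} and Jiang \cite{Ji}, and the untwisted sector of an orbifold is
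considered by Beckmann and Song \cite{BS}. Our proof for twisted sectors is a
direct computation. It is modelled on the use of the addition law of the
cotangent in the dynamical Yang--Baxter equation for quadratic Lie algebras; see
\cite{AM}. The proof of Theorem \ref{pos} uses the $SU(2)$-invariance of
hyperk\"ahler curvature, as in \cite{Ve}, and a Gaussian representation of the
Todd class. The latter is a form of L\'evy's area formula, which entered index
theory through Bismut's work \cite{Bi}. Positivity of the coefficients of the
Riemann--Roch polynomial of a hyperk\"ahler manifold was proved by another method
in \cite{Ji}.

\section{Characteristic forms of hyperk\"ahler orbifolds}\label{sec2}

This section fixes the differential forms which represent the classes in
\eqref{kawasaki}, and records an integrality property of Chern numbers.

\subsection{Metrics and curvature}
By Yau's theorem for orbifolds \cite{Ca,Fa}, a symplectic orbifold has a
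Ricci-flat K\"ahler metric. By Bochner's formula, all holomorphic forms are
parallel. Together with Hodge symmetry, this gives
\begin{equation}\label{chibound}
\chi(\cO_X)\leq\sum_p h^{p,0}(X)\leq4^n .
\end{equation}
After replacing $\sigma$ by the unitary part of its polar decomposition, we may
assume that at every point there is a unitary coframe $dz_j,dw_j$ with
$\sigma=\sum_jdz_j\wedge dw_j$. If $X$ is primitive, this only rescales $\sigma$.
A symplectic orbifold with such a metric and such a form will be called a
\emph{hyperk\"ahler orbifold}. Its local groups lie in the compact group
$\Sp(n)$. Fixed loci in its charts are totally geodesic, and their tangent spaces
are quaternionic subspaces. Hence the effective orbifold $F^\eff$ underlying a
sector is again hyperk\"ahler.

A real $2$-form on a quaternionic Hermitian space of complex dimension $2k$ is
called \emph{invariant} if it has type $(1,1)$ for all the complex structures
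defined by the quaternions. The invariant forms constitute the subspace
$\mathfrak{sp}(k)\subset\bigwedge^2$.

\begin{lem}\label{linalg}
Let $\beta$ be an invariant $2$-form, with $k\geq1$. Then
$(-1)^k\beta^{2k}\geq0$. Moreover, $-\beta^2(\sigma\bar\sigma)^{k-1}$ is a
positive definite quadratic function of $\beta$.
\end{lem}

\begin{proof}
Conjugating $\beta$ into a Cartan subalgebra of $\mathfrak{sp}(k)$, we write
\[
\beta=\sum_jb_j\beta_j,\quad \sigma=\sum_j\sigma_j,\qquad
\beta_j=i(dz_j\wedge d\bar z_j-dw_j\wedge d\bar w_j),\quad
\sigma_j=dz_j\wedge dw_j,
\]
with $b_j\in\bR$. We have $\beta_j^2=-2\sigma_j\bar\sigma_j$ and
$\beta_j\sigma_j=\beta_j\bar\sigma_j=0$. The form
$\nu=\prod_j\sigma_j\bar\sigma_j$ is positive, and
\[
(-1)^k\beta^{2k}=(2k)!\prod_jb_j^2\cdot\nu,\qquad
-\beta^2(\sigma\bar\sigma)^{k-1}=2\,((k-1)!)^2\sum_jb_j^2\cdot\nu .\qedhere
\]
\end{proof}

Let $F$ be a sector of a hyperk\"ahler orbifold $X$. We denote by $A$ the
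curvature of the pulled-back Levi-Civita connection on $E$, multiplied by
$i/2\pi$. As $g$ is parallel and unitary, \eqref{eigen} is a parallel orthogonal
decomposition, and $A=\bigoplus_\zeta A_\zeta$. For every Hermitian endomorphism
$\xi$ of a fibre of $E$,
\begin{equation}\label{invariant}
\tr(\xi A)\ \text{ is an invariant real $2$-form on $F$.}
\end{equation}
Indeed, the Riemann tensor of $X$ lies in the symmetric square of
$\mathfrak{sp}(n)$, and an invariant form restricts to an invariant form on a
quaternionic subspace.

\subsection{Kawasaki's formula}
For a root of unity $\zeta$, define a power series $f_\zeta$ without constant
term by
\begin{equation}\label{fzeta}
e^{f_1(x)}=\frac{e^{x/2}-e^{-x/2}}{x},\qquad
e^{f_\zeta(x)}=\frac{\zeta e^{x/2}-e^{-x/2}}{\zeta-1}\quad(\zeta\neq1).
\end{equation}
We put
\[
S:=\sum_\zeta\tr f_\zeta(A_\zeta),\qquad v_F:=e^{-S/2}.
\]
Since $\tr A=0$, the usual Lefschetz--Todd form of $F$ is
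\[
\td_F=\frac{\td(T_F)}{\prod_{\zeta\neq1}\det(1-\zeta^{-1}e^{-A_\zeta})}
=\frac{e^{-S}}{\det(1-g|_N)} .
\]
The eigenvalues of $g$ come in conjugate pairs, so
$0<\det(1-g|_N)\leq4^n$. Kawasaki's theorem \cite{Kaw} states that, for a
holomorphic orbifold vector bundle $\cV$ whose restriction to $F$ has
eigenbundles $\cV_\zeta$,
\begin{equation}\label{kawasaki2}
\chi(X,\cV)=\sum_F\int_F\Big(\sum_\zeta\zeta\operatorname{ch}(\cV_\zeta)\Big)\td_F .
\end{equation}
Formula \eqref{kawasaki} is the case $\cV=\cO_X$.

\begin{lem}\label{integral}
If all local groups of $X$ have order at most $M$, then the Chern numbers of all
sectors lie in $(M!)^{-4n-1}\bZ$.
\end{lem}

\begin{proof}
A monomial of degree $2k$ in the Chern classes defines a class
$\alpha\in H^{4k}(BF,\bZ)$ on the classifying space of $F$. Let $p:BF\to|F|$ be
the map to the underlying space. The stalks of $R^qp_*\bZ$ are cohomology groups
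of the local groups of $F$, so they are annihilated by $M!$ for $q>0$. By the
Leray spectral sequence, $(M!)^{4k}\alpha$ comes from $H^{4k}(|F|,\bZ)$. The
orbifold integral of such a class is an integer divided by the order of the
generic local group of $F$.
\end{proof}

\section{Positivity of the delocalized Todd class}

In this section we write $e^{-S}$ as an average of exponentials of $2$-forms, and
then apply Lemma \ref{linalg} at each point.

Let $u$ be a standard complex Gaussian vector in $\bC^r$, and let $B$ be an
$r\times r$ matrix with commuting entries. Wick's formula gives
\[
\bE\,(u^*Bu)^m=\sum_{\pi\in\Sigma_m}\ \prod_{c\text{ cycle of }\pi}\tr B^{|c|}.
\]
Summing over cycle types, as in \cite[Ch.~I, (2.14)]{Mc}, we obtain the identity
of formal series
\begin{equation}\label{wick}
\bE\exp\big(z\tr(uu^*B)\big)
=\exp\Big(\sum_{m\geq1}\tr(B^m)\frac{z^m}{m}\Big)=\det(1-zB)^{-1}.
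\end{equation}

\begin{proof}[Proof of Theorem \ref{pos}]
The case $k=0$ is clear, so let $k\geq1$. We work at one point of a chart of $F$
and choose unitary bases of the spaces $E_\zeta$. Let $\mathfrak h$ be the real
vector space of Hermitian matrices which preserve each $E_\zeta$.

Write $\zeta=e^{i\vartheta}$ with $-\pi<\vartheta\leq\pi$. For $m\in\bZ$ put
$a_{\zeta,m}=(\vartheta+2\pi m)^{-1}$, with the exception $a_{1,0}=0$. Euler's
product for the sine gives
\begin{equation}\label{euler}
e^{-f_\zeta(x)}=\lim_{L\to\infty}\prod_{|m|\leq L}(1-ia_{\zeta,m}x)^{-1},
\end{equation}
uniformly near $x=0$, and hence coefficientwise. Take independent standard
Gaussian vectors $u_{\zeta,m}\in E_\zeta$, and define a random element of
$\mathfrak h$ by
\[
\Xi=\lim_{L\to\infty}\sum_\zeta\sum_{|m|\leq L}
a_{\zeta,m}\,u_{\zeta,m}u_{\zeta,m}^* .
\]
The limit exists in $L^p$ for every finite $p$. Indeed, the means converge
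because the symmetric sums $\sum_{|m|\leq L}a_{\zeta,m}$ do. The centred terms
are independent with square-summable coefficients, so their sums converge by the
Marcinkiewicz--Zygmund inequality. By \eqref{wick} and \eqref{euler},
\begin{equation}\label{levy}
e^{-S}=\bE\exp\big(i\tr(\Xi A)\big).
\end{equation}

Fix a positive volume form $\nu$ at our point, and define a homogeneous
polynomial $P$ of degree $2k$ on $\mathfrak h$ by
\[
P(\xi)\,\nu=\frac{(-1)^k}{(2k)!}\big(\tr(\xi A)\big)^{2k}.
\]
By \eqref{invariant} and Lemma \ref{linalg}, $P\geq0$. By \eqref{levy}, the
component of top degree of $e^{-S}$ is $\bE P(\Xi)\cdot\nu$. This proves
$t(F)\geq0$.

The law of $\Xi$ is absolutely continuous on $\mathfrak h$. To see this, retain
for each $\zeta$ only the terms with
$1\leq m\leq\operatorname{rank}E_\zeta$. Their coefficients are positive, so
their sum is a polynomial map of the Gaussian vectors whose image contains all
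positive definite elements of $\mathfrak h$. This map is a submersion almost
everywhere. Thus the retained sum has a density, and it is independent of the
remaining terms.

It follows that the linear functional $P'\mapsto\bE P'(\Xi)$ is strictly positive
on the non-zero elements of the closed cone of non-negative homogeneous
polynomials of degree $2k$ on $\mathfrak h$. By compactness of the unit sphere,
all coefficients of $P$ are bounded in absolute value by $C_1\,\bE P(\Xi)$. The
constant $C_1$ depends only on the law of $\Xi$ and on $k$, that is, only on the
eigenvalues of $g$ and their multiplicities.

The coefficients of $P\nu$ are, up to fixed non-zero factors, the monomials of
degree $2k$ in the coordinates of $A$ with respect to a basis of $\mathfrak h$.
A monomial of degree $2k$ in the Chern forms of the $E_\zeta$ is a fixed linear
combination of these. Its absolute value is therefore at most
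$C_2\,\bE P(\Xi)\cdot\nu$. After integration, the corresponding Chern number has
absolute value at most $C_2\int_Fe^{-S}\leq4^nC_2\,t(F)$.
\end{proof}

\section{A Hitchin--Sawon formula for twisted sectors}

In this section we show that the classes $v_F$ of all sectors satisfy one and the
same second order equation, and we derive Theorem \ref{hs} from it.

\subsection{The equation}
Let $F$ be a sector of dimension $2k$ of a hyperk\"ahler orbifold $X$. Denote by
$\Lambda$ the contraction with the holomorphic bivector dual to $\sigma|_F$,
normalized by $\Lambda\sigma=k$. It maps forms of type $(p,q)$ to forms of type
$(p-2,q)$ and commutes with $\bar\partial$. In the coordinates of Lemma
\ref{linalg} one checks that
\begin{equation}\label{contract}
\alpha\wedge\sigma^{k-1}=\frac1k\,(\Lambda\alpha)\wedge\sigma^k,\qquad
\alpha'=\frac1{(k!)^2}\,(\Lambda^k\alpha')\wedge\sigma^k
\end{equation}
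for $\alpha$ of type $(2,q)$ and $\alpha'$ of type $(2k,q)$. Using the operator
$\Lambda$ of the untwisted sector, put
\[
\tau_X:=\Lambda\big(c_2(X)/24\big)\in H^{0,2}(X).
\]
Note that $c_2(X)/24$ is the component of type $(2,2)$ of $v_X$.

\begin{thm}\label{equation}
For every sector $F$ of a hyperk\"ahler orbifold $X$, the identity
\begin{equation}\label{eq}
\Lambda v_F=\tau_X|_F\wedge v_F
\end{equation}
holds in the Dolbeault cohomology of $F$.
\end{thm}

\begin{proof}
We write $\equiv$ for equality modulo $\bar\partial$-exact forms. Choose a local
frame $e_a$ of $E$ adapted to \eqref{eigen}, and let $e^a$ be the frame with
$\sigma(e_a,e^b)=\delta_a^b$. The indices $a,b,c$ run over the whole frame, and
the index $l$ runs over its part in $E_1=T_F$. Repeated indices are summed. The
tensor $e_a\otimes e^a$ is antisymmetric, and
\[
u=\sigma(u,e^a)e_a,\qquad \tr\phi=\sigma(\phi e_a,e^a).
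\]
Let $\phi^*$ be the adjoint of an endomorphism $\phi$ with respect to $\sigma$,
and let $\Pi_\zeta$ be the projector onto $E_\zeta$. Then $A^*=-A$ and
$\Pi_\zeta^*=\Pi_{\zeta^{-1}}$.

\smallskip
\noindent\emph{Step 1: the Jacobi identity.} This step is due to \cite{RW,Kap}.
For a vector $u$ of type $(1,0)$ on $X$, let $R_u$ be the contraction with $u$ of
the normalized curvature of $T_X$. It is a $(0,1)$-form with values in the
endomorphisms of $T_X$. Put $\rho(u,u',u'')=\sigma(R_uu',u'')$. Since $\sigma$ is
parallel, the Bianchi identities show that $\rho$ is a $\bar\partial$-closed
$(0,1)$-form with values in $\operatorname{Sym}^3T_X^*$. The curvature applied to
$\rho$ therefore equals $\bar\partial\partial^\nabla\rho$.

We use this exactness in two ways. First, pulling it back to $F$ as an identity
of $(1,2)$-forms gives
\begin{equation}\label{der}
\rho(A\,\cdot,\cdot,\cdot)+\rho(\cdot,A\,\cdot,\cdot)
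+\rho(\cdot,\cdot,A\,\cdot)\equiv0 .
\end{equation}
Second, we regard it as an identity of $(0,2)$-forms on $X$ with values in
$(T_X^*)^{\otimes4}$, and then pull it back to $F$. With the notation
$H(u_1,u_2\,|\,u_3,u_4)=\rho(u_1,u_2,e_c)\wedge\rho(u_3,u_4,e^c)$, this gives the
following relation between forms with values in $(E^*)^{\otimes4}$:
\begin{equation}\label{jac}
H(u_1,u_2\,|\,u_3,u_4)+H(u_1,u_3\,|\,u_2,u_4)+H(u_1,u_4\,|\,u_2,u_3)\equiv0 .
\end{equation}
Both relations may be contracted with any $\bar\partial$-closed tensor-valued
form, in particular with tensors built from $\rho$, $A$, $\sigma$ and the
$\Pi_\zeta$.

\smallskip
\noindent\emph{Step 2: a calculus of power series.} Let
$h=(h_{\zeta_1\zeta_2\zeta_3})$ be a family of power series in $x_1,x_2,x_3$,
indexed by triples of eigenvalues. We define a form $\theta[h]$ on $F$, linear in
$h$, by assigning to the monomial $x_1^{m_1}x_2^{m_2}x_3^{m_3}$ in position
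$(\zeta_1,\zeta_2,\zeta_3)$ the form
\[
\rho\big(A^{m_1}\Pi_{\zeta_1}e_a,\ A^{m_2}\Pi_{\zeta_2}e_b,\
A^{m_3}\Pi_{\zeta_3}e_c\big)\wedge\rho(e^a,e^b,e^c).
\]
This operation has three properties.
\begin{enumerate}
\item[(i)] It is invariant under permutations of the three pairs
$(\zeta_j,x_j)$, because $\rho$ is symmetric.
\item[(ii)] Only triples with $\zeta_1\zeta_2\zeta_3=1$ contribute, because
$\rho$ is $g$-invariant and $g$ acts trivially on forms on $F$.
\item[(iii)] If $h$ is divisible by $x_1+x_2+x_3$, then $\theta[h]\equiv0$, by
\eqref{der}.
\end{enumerate}
From now on we consider only triples as in (ii). For the constant family $1$, the
form $\theta[1]$ is the restriction to $F$ of the $(0,2)$-form
$\Theta=\rho(e_a,e_b,e_c)\wedge\rho(e^a,e^b,e^c)$, which is defined on all
of $X$.

\smallskip
\noindent\emph{Step 3: the derivatives of $S$.} For $u\in T_F$, the contraction
$\iota_u$ is an odd derivation with $\iota_uA=R_u$ and $\iota_u\rho=0$. Put
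$\Delta=\iota_{e_l}\iota_{e^l}$, so that $\Delta=-2\Lambda$. As $S$ is even,
\begin{equation}\label{leibniz}
\Delta v_F=\Big(-\tfrac12\Delta S
+\tfrac14\,\iota_{e_l}S\wedge\iota_{e^l}S\Big)\wedge v_F .
\end{equation}
By \eqref{fzeta}, the derivative of $f_\zeta$ is the power series
\[
r_\zeta(x)=\frac12\cdot\frac{\zeta e^x+1}{\zeta e^x-1}
-\frac{\delta_{\zeta,1}}{x},
\qquad\text{and}\qquad r_{\zeta^{-1}}(-x)=-r_\zeta(x).
\]
Let $r=\sum_\zeta r_\zeta(A)\Pi_\zeta$. Then $r^*=-r$, so the tensor
$re_a\otimes e^a$ is symmetric. We abbreviate $r_{(j)}=r_{\zeta_j}(x_j)$ and
$\delta_j=\delta_{\zeta_j,1}$.

For $u\in T_F$ we have
\begin{equation}\label{first}
\iota_uS=\tr(rR_u)=\rho(u,re_a,e^a).
\end{equation}
The last expression makes sense for every $u\in E$, and it vanishes for $u\in N$
by $g$-invariance. Hence the sum over $l$ in the quadratic term of
\eqref{leibniz} may be extended to the whole frame. Using \eqref{jac} and the
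symmetry of $re_b\otimes e^b$, we get
\begin{equation}\label{quadratic}
\iota_{e_l}S\wedge\iota_{e^l}S=H(re_a,e^a\,|\,re_b,e^b)
\equiv-2H(re_a,re_b\,|\,e^a,e^b)=-2\,\theta[r_{(2)}r_{(3)}].
\end{equation}

Next, \eqref{first} gives $\Delta S=\tr\big((\iota_{e_l}r)R_{e^l}\big)$, and
$\iota_u(A^m)=\sum_{p+q=m-1}A^pR_uA^q$. For $\phi=A^p\Pi_\zeta$ and
$\psi=A^q\Pi_\zeta$ we have
\begin{align*}
\tr(\phi R_{e_l}\psi R_{e^l})
&=\rho(e_l,\psi e_b,\phi^*e^a)\wedge\rho(e^l,e^b,e_a)\\
&=-\rho(e_l,\psi e_b,\phi^*e_a)\wedge\rho(e^l,e^b,e^a).
\end{align*}
This is $-\theta$ applied to the monomial $x_2^q(-x_3)^p$ in position
$(1,\zeta,\zeta^{-1})$. The sum over $p+q=m-1$ is the divided difference of $x^m$
at $x_2$ and $-x_3$. Therefore
\begin{equation}\label{laplace}
\Delta S=-\theta\Big[\delta_1\frac{r_{(2)}+r_{(3)}}{x_2+x_3}\Big],
\end{equation}
where the expression in brackets is a power series.

\smallskip
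\noindent\emph{Step 4: the addition law.} By \eqref{leibniz}, \eqref{quadratic},
\eqref{laplace} and (i),
\[
\Delta v_F\equiv-\tfrac16\,\theta[h]\wedge v_F,\qquad
h=\sum_{\rm cyclic}\Big(r_{(2)}r_{(3)}
-\delta_1\frac{r_{(2)}+r_{(3)}}{x_2+x_3}\Big).
\]
By (iii) it suffices to evaluate $h$ on the plane $x_1+x_2+x_3=0$. There the
three quantities $y_j=\zeta_je^{x_j}$ have product $1$. Hence the functions
\[
\gamma_j=\frac12\cdot\frac{y_j+1}{y_j-1}=r_{(j)}+\frac{\delta_j}{x_j}
\]
satisfy $\gamma_1\gamma_2+\gamma_2\gamma_3+\gamma_3\gamma_1=-1/4$. Expanding the
left-hand side, we find
\[
h+\sum_{\rm cyclic}\frac{\delta_2\delta_3}{x_2x_3}=-\frac14 .
\]
Either at most one $\delta_j$ is non-zero, or all three are equal to $1$. In both
cases the cyclic sum vanishes on the plane. Thus
$\Delta v_F\equiv\frac1{24}\Theta|_F\wedge v_F$, that is,
\[
\Lambda v_F\equiv-\tfrac1{48}\,\Theta|_F\wedge v_F .
\]
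For $F=X$, the component of type $(0,2)$ of this relation reads
$\tau_X=-[\Theta]/48$. This proves \eqref{eq}.
\end{proof}

\subsection{Balanced orbifolds}
Primitivity is not inherited by fixed loci. The following weaker condition is
better suited to induction.

\begin{df}
A hyperk\"ahler orbifold $X$ is \emph{balanced} if $\tau_X=\lambda[\bar\sigma]$
for some $\lambda>0$. In particular, a point is balanced.
\end{df}

\begin{proof}[Proof of Theorem \ref{hs}]
Let $X$ be any hyperk\"ahler orbifold of positive dimension with
$\tau_X=\lambda[\bar\sigma]$ for some $\lambda\in\bC$. This holds when $X$ is
primitive, since then $H^{0,2}(X)=\bC[\bar\sigma]$. By the first formula in
\eqref{contract}, $\lambda$ is given by \eqref{lambda}. The class $c_2(X)$ is
represented by
\[
-\tfrac12\tr A^2=-\tfrac12\sum_\alpha\big(\tr(\xi_\alpha A)\big)^2,
\]
where $\xi_\alpha$ is an orthonormal basis of the Hermitian matrices. By
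\eqref{invariant} and Lemma \ref{linalg}, $\lambda\geq0$, with equality only if
$X$ is flat. A compact flat orbifold is the quotient of Euclidean space by a
crystallographic group, and so, by Bieberbach's theorem, a finite quotient of a
torus; see \cite[\S7.5 and \S13.3]{Ra}.

Let $v_p$ be the component of type $(p,p)$ of $v_F$. Equation \eqref{eq} says that
$\Lambda v_p=\lambda\bar\sigma\wedge v_{p-2}$ in Dolbeault cohomology. Hence
$\Lambda^kv_{2k}=\lambda^k\bar\sigma^k$, and the second formula in
\eqref{contract} gives \eqref{hsformula}.
\end{proof}

\begin{rem}\label{nonzero}
The proof shows that \eqref{hsformula} holds for every balanced orbifold. Its
left-hand side is a linear combination of Chern numbers of $F$. Consequently,
every sector of a balanced orbifold has a non-zero Chern number. The proof also
shows that a primitive symplectic orbifold is either flat or balanced.
\end{rem}

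\begin{example}
Let $\Sigma$ be a K3 surface with a symplectic involution, and let $X$ be the
quotient of $\Sigma^{[2]}$ by the induced involution. The fixed locus in
$\Sigma^{[2]}$ consists of a K3 surface $F_0$ and of $m$ isolated points.
Normalize the symplectic form of $\Sigma$ by $\int_\Sigma\sigma\bar\sigma=1$. On
$\Sigma^{[2]}$ we then have $\int(\sigma\bar\sigma)^2=2$ and
$\int c_2\,\sigma\bar\sigma=30$, so $\lambda=5/4$. Moreover,
$\int_{F_0}\sigma\bar\sigma=2$. Formula \eqref{hsformula} becomes
$1+\frac18\int_{F_0}c_2(N)=\frac52$, which gives $\int_{F_0}c_2(N)=12$. The
holomorphic Lefschetz formula now reads $3=\frac m{16}+\frac14(2+3)$. We recover
the known value $m=28$; see \cite{Cam}.
\end{example}

\section{Bounds for the singularities}

In this section we study large finite subgroups of $\Sp(n)$ and their fixed
loci, and then prove the boundedness statements of the Introduction.

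\subsection{Large local groups}
If an eigenvalue is written as $e^{i\vartheta}$ with $-\pi<\vartheta\leq\pi$, we
call $|\vartheta|$ its \emph{angle}.

\begin{lem}\label{group}
Let $Q\geq40$ be an integer and put $B=2nQ^n$. Let $G\subset\Sp(n)$ be a finite
group, acting on $V=\bC^{2n}$, with $|G|>j_nB^n$. Then there is a subspace
$W\neq V$, with pointwise stabilizer $K\subset G$, such that the set
$K^\circ=\{g\in K: V^g=W\}$ has the following properties.
\begin{enumerate}
\item[(a)] $K^\circ$ contains an element $g_1$ whose angles on $W^\perp$ are all
at least $\pi/4n$, and an element $g_2$ whose angles on $W^\perp$ are all at most
$2\pi/Q$.
\item[(b)] $\displaystyle\frac1{|K|}\sum_{g\in K^\circ}
\frac1{\det(1-g|_{W^\perp})}\geq\frac{Q}{8\pi^2j_n}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Gamma_0\subset G$ be abelian of index at most $j_n$. It acts on $V$ with
characters $\chi_1^{\pm1},\dots,\chi_n^{\pm1}$. As long as some $\chi_j$ is
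non-trivial and of order at most $B$ on the current subgroup, replace this
subgroup by the kernel of $\chi_j$ in it. After at most $n$ steps we reach a
subgroup $\Gamma$ of index at most $B^n$ in $\Gamma_0$. By hypothesis,
$\Gamma\neq1$. After renumbering, $\chi_1,\dots,\chi_d$ have order greater than
$B$ on $\Gamma$, and the other characters are trivial on $\Gamma$, with
$1\leq d\leq n$.

Put $W=V^\Gamma$. By construction, $\Gamma$ is the common kernel of
$\chi_{d+1},\dots,\chi_n$ in $\Gamma_0$. Thus $\Gamma=\Gamma_0\cap K$, and
$|K|\leq j_n|\Gamma|$. An element of $\Gamma$ lies in $K^\circ$ exactly when it
lies in the kernel of none of $\chi_1,\dots,\chi_d$.

For $j\leq d$, the proportion of $g\in\Gamma$ for which $\chi_j(g)$ has angle
less than $\pi/4n$ is at most $\frac1{4n}+\frac1B$. These proportions add up to
less than $1$, which gives $g_1$.

Divide the circle into $Q$ equal arcs and apply the pigeonhole principle to
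$(\chi_1,\dots,\chi_d)$. Taking quotients of elements in one box, we find at least
$Q^{-d}|\Gamma|$ elements whose angles are all at most $2\pi/Q$. At most
$n|\Gamma|/B\leq\frac12Q^{-d}|\Gamma|$ elements of $\Gamma$ lie outside
$K^\circ$. So at least $\frac12Q^{-d}|\Gamma|$ elements qualify as $g_2$. Each of
them satisfies
\[
\det(1-g|_{W^\perp})=\prod_{j\leq d}|1-\chi_j(g)|^2\leq(2\pi/Q)^{2d}.
\]
All terms in (b) are positive, so its left-hand side is at least
$\frac1{2j_n}(Q/4\pi^2)^d$. Since $Q>4\pi^2$, this proves (b).
\end{proof}

\begin{prop}\label{flat}
Let $X$ be a balanced orbifold of dimension $2n$, and let $Q\geq40n^2$ be an
integer. Suppose that $X$ has a local group of order greater than
$j_n(2nQ^n)^n$. Then there is a balanced orbifold $X'$ of dimension less than
$2n$ such that
\[
\chi(\cO_X)\geq\frac{Q}{8\pi^2j_n}\int_{X'}\td(T_{X'}).
\]
\end{prop}

\begin{proof}
Let $G=G_x$ be the given local group, and let $W,K,g_1,g_2$ be as in Lemma
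\ref{group}.

\smallskip
\noindent\emph{The fixed locus and its coverings.} For each chart $[U/G']$ of
$X$, form the disjoint union of the distinct subsets of $U$ of the form $U^g$,
with $g\in G'$. The group $G'$ acts on this union. The resulting charts glue to a
compact orbifold, finite over $X$, whose points are the pairs consisting of a
point of $X$ and the fixed subspace of an element of its local group. Let $Z$ be
the connected component containing $(x,W)$, and write $\dim Z=2k<2n$. The
restriction of $T_X$ to $Z$ is a parallel direct sum $T_Z\oplus N$.

The pointwise stabilizers of the subspaces form a local system of groups on $Z$
with fibre $K$. In particular, the generic local group of $Z$ has order $|K|$.
Let $X'=Z^\eff$. This is a hyperk\"ahler orbifold with the same differential forms
as $Z$, and $\int_Z=|K|^{-1}\int_{X'}$.

Let $\widetilde Z\subset IX$ be the set of pairs $(x',g)$ for which the fixed
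subspace of $g$ defines a point of $Z$. It is a union of sectors, and
$\widetilde Z\to Z$ is a finite covering with fibre $K^\circ$. We also need the
finite covering of $Z$ whose fibre at a point is the set of isomorphisms from $K$
to the fibre of the local system. Let $Y$ be its component through the identity
of $K$. On $Y$, each $g\in K$ acts as a parallel automorphism of $T_X|_Y$. If
$g\in K^\circ$, this action makes $Y$ a finite covering of a sector in
$\widetilde Z$.

\smallskip
\noindent\emph{The normal bundle is flat.} There is nothing to prove if $k=0$, so
assume $k\geq1$. For $g\in K^\circ$, let $v_2(g)$ be the pull-back to $Y$ of the
component of type $(2,2)$ of $v_F$, where $F$ is the corresponding sector. For
$\zeta=e^{i\vartheta}\neq1$ we have
\[
f_\zeta(x)=-\frac i2\cot\frac\vartheta2\cdot x
+\frac{x^2}{8\sin^2(\vartheta/2)}+\cdots,\qquad
f_1(x)=\frac{x^2}{24}+\cdots .
\]
Therefore
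\begin{equation}\label{v2}
v_2(g)=-\frac1{48}\tr A_1^2
-\frac1{16}\sum_{\zeta\neq1}\frac{\tr A_\zeta^2}{\sin^2(\vartheta/2)}
-\frac1{32}\Big(\sum_{\zeta\neq1}\cot\frac\vartheta2\cdot\tr A_\zeta\Big)^2 .
\end{equation}
By Theorem \ref{equation},
\begin{equation}\label{degtwo}
\Lambda v_2(g)=\lambda[\bar\sigma]\quad\text{in }H^{0,2}(Y).
\end{equation}
In view of \eqref{contract}, the integral
$\int_Yv_2(g)(\sigma\bar\sigma)^{k-1}$ does not depend on $g\in K^\circ$. The
first term of \eqref{v2} does not depend on $g$ either. Hence neither does the
contribution $I(g)$ of the other two terms to this integral.

Let $A_N$ be the normalized curvature of $N$, and put
\[
\mathcal E=-\int_Y\tr(A_N^2)\,(\sigma\bar\sigma)^{k-1}.
\]
By \eqref{invariant} and Lemma \ref{linalg}, $\mathcal E$ is a positive multiple
of the squared $L^2$-norm of $A_N$. For the same reason, each summand in
\eqref{v2} has a non-negative integral against $(\sigma\bar\sigma)^{k-1}$.

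For $g_2$ we have $|\sin(\vartheta/2)|\leq\pi/Q$, so
\[
I(g_2)\geq\frac{Q^2}{16\pi^2}\,\mathcal E .
\]
For $g_1$, both $|\sin(\vartheta/2)|^{-1}$ and $|\cot(\vartheta/2)|$ are at most
$4n$. The second term of \eqref{v2} thus contributes at most $n^2\mathcal E$. The
third term is $-\frac1{32}(\tr(\xi A_N))^2$ for a Hermitian $\xi$ with
$\tr\xi^2\leq2n(4n)^2$. By the Cauchy--Schwarz inequality it contributes at most
$n^3\mathcal E$. Hence $I(g_1)\leq2n^3\mathcal E$. As $I(g_1)=I(g_2)$ and
$Q^2>32\pi^2n^3$, we conclude that $\mathcal E=0$. So $A_N=0$ on $Y$, and
therefore on $Z$.

\smallskip
\noindent\emph{Conclusion.} If $k\geq1$, then \eqref{v2} now shows that $v_2(g)$
is the pull-back of $c_2(X')/24$. Pull-back to a finite covering is injective on
Dolbeault cohomology, so \eqref{degtwo} gives $\tau_{X'}=\lambda[\bar\sigma]$.
Thus $X'$ is balanced. If $k=0$, then $X'$ is a point, which is balanced as well.

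On the sectors in $\widetilde Z$ we have $\td_F=\td(T_F)/\det(1-g|_N)$. By Theorem
\ref{pos}, discarding all other sectors can only decrease the sum in
\eqref{kawasaki}. Summing over the fibres of $\widetilde Z\to Z$, we obtain
\[
\chi(\cO_X)\geq\sum_{F\subset\widetilde Z}t(F)
=\frac1{|K|}\sum_{g\in K^\circ}\frac1{\det(1-g|_{W^\perp})}
\int_{X'}\td(T_{X'}).
\]
The last integral is non-negative by Theorem \ref{pos}, and Lemma \ref{group}(b)
completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main} and of its corollaries}

\begin{prop}\label{induction}
For every $n\geq0$ there are $M_n$ and $\varepsilon_n>0$ such that, for every
balanced orbifold of dimension $2n$, all local groups have order at most $M_n$
and all sectors satisfy $t(F)\geq\varepsilon_n$.
\end{prop}

\begin{proof}
We use induction on $n$, starting from $M_0=\varepsilon_0=1$. For $n\geq1$, choose
an integer $Q\geq40n^2$ with
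\[
\frac{Q}{8\pi^2j_n}\cdot\min_{k<n}\varepsilon_k>4^n,
\]
and put $M_n=j_n(2nQ^n)^n$. Suppose that some local group had order greater than
$M_n$, and let $X'$ be given by Proposition \ref{flat}, with $\dim X'=2k$. The
induction hypothesis, applied to the untwisted sector of $X'$, gives
$\int_{X'}\td(T_{X'})\geq\varepsilon_k$. Then $\chi(\cO_X)>4^n$, which contradicts
\eqref{chibound}.

Thus the local groups have order at most $M_n$, and only finitely many lists of
eigenvalues can occur on the sectors. So Theorem \ref{pos} holds for all of them
with a constant $C_n$ depending only on $n$. By Remark \ref{nonzero}, each sector
has a non-zero Chern number. By Lemma \ref{integral}, this number has absolute
value at least $(M_n!)^{-4n-1}$. We can therefore take
$\varepsilon_n=C_n^{-1}(M_n!)^{-4n-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Remark \ref{nonzero}, $X$ is balanced or flat. Suppose first that it is
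balanced. Then (a) is part of Proposition \ref{induction}. The same proposition,
with \eqref{kawasaki} and \eqref{chibound}, shows that there are at most
$4^n/\varepsilon_n$ sectors. The singular locus is the union of the images of the
twisted sectors, and these images are irreducible. This proves (b). Each sector
satisfies $t(F)\leq4^n$. Its Chern numbers therefore have absolute value at most
$4^nC_n$, and they lie in $(M_n!)^{-4n-1}\bZ$. This proves (c).

If $X$ is flat, it is the quotient of $\bR^{4n}$ by a crystallographic group. Up
to affine conjugation there are finitely many such groups \cite[\S7.5]{Ra}, which
gives (a) and (b). The Chern numbers of the sectors of positive dimension vanish.
The only Chern number of a sector of dimension zero is the inverse of the order
of its local group. This gives (c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
(a) There are finitely many conjugacy classes of subgroups of $GL_{2n}(\bC)$ of
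order at most $M(n)$. The local class group at $x$ is annihilated by $|G_x|$.

(b) By \eqref{kawasaki2} and Theorem \ref{main}, the numbers
$\chi(X,\Omega^p_X)$ take finitely many values. By Hodge theory for K\"ahler
orbifolds, they determine the $\chi_y$-genus, the signature and the topological
Euler characteristic.

The stringy Euler characteristic is $\sum_Fe(|F|)$, and the number of terms is
bounded. Formula \eqref{kawasaki2}, applied to $\sum_p(-1)^p\Omega^p$ on $F^\eff$,
expresses $e(|F|)$ as the sum of the top Chern numbers of the tangent bundles of
the sectors $F'$ of $F^\eff$. The local groups of $F^\eff$ have order at most
$M(n)$. Hence Theorem \ref{pos} and \eqref{chibound}, applied to $F^\eff$, give
\[
\big|e(|F|)\big|\leq C\sum_{F'}t(F')=C\,\chi(\cO_{F^\eff})\leq4^nC,
\]
with $C$ depending only on $n$.

(c) Here $X$ is balanced. The singular locus has codimension at least two, so a
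connected covering of $X_{\rm reg}$ of finite degree $d$ extends to an orbifold
covering $\widetilde X\to X$. The orbifold $\widetilde X$ is hyperk\"ahler, and by
Theorem \ref{pos}
\[
d\,\varepsilon_n\leq d\int_X\td(T_X)=\int_{\widetilde X}\td(T_{\widetilde X})
\leq\chi(\cO_{\widetilde X})\leq4^n .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The twisted sectors above an isolated singular point with local group $G$
contribute
\[
\frac1{|G|}\sum_{g\neq1}\frac1{\det(1-g)}
\geq\frac{|G|-1}{4^n|G|}\geq2^{-2n-1}
\]
to \eqref{kawasaki}. The first assertion now follows from Theorem \ref{pos}.

If such a point exists, then $\chi(\cO_X)\geq1$. Let $\Gamma\subset G$ be abelian
of order $m\geq|G|/j_n$. The second assertion is clear if $m=1$. Otherwise let
$Q\geq1$ be the largest integer with $Q^n<m$, so that $m\leq(2Q)^n$. By the
pigeonhole principle, $\Gamma$ contains an element $g\neq1$ whose angles are all
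at most $2\pi/Q$. Keeping only its term in the above sum, we get
\[
\chi(\cO_X)\geq\frac1{|G|}\Big(\frac Q{2\pi}\Big)^{2n}
\geq\frac{m^2}{(4\pi)^{2n}|G|}\geq\frac{|G|}{j_n^2(4\pi)^{2n}} .\qedhere
\]
\end{proof}

\begin{rem}
Theorem \ref{main}(b) counts components of fixed loci of single elements. A
deeper stratum of the singular locus may be fixed by a non-cyclic group without
being a component of the fixed locus of any of its elements. Theorem
\ref{main}(a) bounds the local groups along such strata, but we make no claim
about their number. Nor do we prove finiteness of deformation types.
\end{rem}

\end{document}
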